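# FEFFERMAN'S THEOREM FOR DOMAINS WITH SMOOTH SHILOV BOUNDARY

Claude

*Autonomous unpublished manuscript*

## Introduction

A biholomorphic map between domains with good boundaries tends to extend to the boundary, although nothing is assumed about its behavior there. For strictly pseudoconvex domains, Margulis, Henkin [He] and Vormoor obtained a Hölder extension, and Range [R] allowed corners. Fefferman [F] proved that for smooth boundaries the extension is smooth. Lewy and Pinchuk showed that it continues holomorphically across real analytic boundaries (see [PSS]). These theorems reduce the classification of domains to the CR geometry of hypersurfaces.

A compact strictly pseudoconvex manifold $M\subset\mathbb C^N$ of higher codimension bounds no domain. Its natural filling is the interior $D$ of its polynomial hull. Maps of such manifolds have been studied by Forstnerič [Fo] and by Tumanov [T1], [T2], who proved that bi-Hölder CR homeomorphisms are smooth if the Levi forms are generating. Scalari and Tumanov [ST] continued germs of biholomorphic maps into products of strictly convex hypersurfaces. All these results start from a map already given on $M$.

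Maps given only on $D$ are understood for Siegel domains [KMO] and for products (see [CV]). We know of no result that produces boundary values on $M$ without such a structure, even when $M$ is a small perturbation of $S^3\times S^3\subset\mathbb C^4$. The difficulty is that $M$ is a small part of $\partial D$. The rest need not be smooth, and it may contain analytic discs. So the usual estimates of the invariant metrics and of the Bergman kernel are unavailable, and it is not even clear that the map carries $M$ into the corresponding manifold $M'$.

In this paper we prove Fefferman's theorem in every codimension for star-shaped hulls. Suppose $M$ and $M'$ are smooth, have generating Levi forms, and consist of strong peak points. Then every biholomorphic map $D\to D'$ extends to a $C^\infty$ diffeomorphism of the closures. If $M$ and $M'$ are real analytic, it continues across the whole of $\partial D$ (Theorem 3.1). No regularity is assumed of the boundaries off $M$ and $M'$ beyond what star-shapedness gives. The theorem covers all $C^2$-small smooth perturbations of the products considered in [ST], provided the factors have positive CR dimension. For these, the hulls are biholomorphic exactly when the manifolds are CR diffeomorphic (Corollary 3.2).

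The new part is the Hölder extension. The passage from Hölder to smooth on $M$ is Tumanov's theorem. We pull back inward vector fields of $D'$, as is customary for starlike maps [Su]. We then pair them with supporting conormals, an idea taken from the theory of extremal discs [L], [T1], [ST]. This gives a Hopf lemma for the hull whose loss decreases as the image approaches the Shilov boundary. Applying it to the map and then to its inverse yields the extension.

## 1. Admissible domains

Let $M\subset\mathbb C^N$ be a compact $C^\infty$ generic manifold of codimension $k\ge1$. Let $K$ be its polynomial hull and $D$ the interior of $K$. Near $p_0\in M$ we use affine coordinates $(z,w)$, $z=x+iy\in\mathbb C^k$, centered at $p_0$, in which $M$ has the equation
$$\rho:=x-h(y,w)=0,\qquad h(0)=0,\quad dh(0)=0 .$$
Let $\Theta=2\partial\rho$ be the $k\times N$ matrix with rows $\Theta_j$. Then $d\rho(a)=\operatorname{Re}\Theta a$ and $T^c_pM=\ker\Theta(p)$.

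The *Levi cone* at $p_0$ is the convex hull of the values of the Levi form $\sum h_{w_i\bar w_l}(0)\xi_i\bar\xi_l$, regarded as a cone in $\mathbb C^N/T_{p_0}M\cong\mathbb R^k$. The Levi form is *generating* if this cone has interior points. The manifold is *strictly pseudoconvex* if, at every point, some real combination of the components of the Levi form is positive definite.

We call $D$ *admissible* if the following two conditions hold.

**(i)** Every $p\in M$ is a *strong peak point*: there are a polynomial $P$ and $c>0$ such that $P(p)=0$ and $\operatorname{Re}P(Z)\ge c|Z-p|^2$ on $M$.

**(ii)** $K$ is star-shaped with respect to every point of some ball. After a translation we take this ball to be $B(0,\delta)$.

An admissible $D$ is a bounded pseudoconvex Lipschitz domain with closure $K$ and Shilov boundary $M$. Every bounded convex domain whose Shilov boundary is a smooth generic manifold satisfying (i) is admissible. This includes bounded symmetric domains and products of strictly convex domains. The next statement gives an open set of examples.

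**Proposition 1.1.** *Suppose $M$ satisfies (i), and for every $p\in M$ the class of the vector $-p$ lies in the interior of the Levi cone at $p$. Then $D$ is admissible. These hypotheses persist under $C^2$-small perturbations of $M$.*

*Proof.* By Boggess and Polking [BP], continuous CR functions extend to wedges in all directions interior to the Levi cone. These wedges lie in $K$, as one sees by extending $1/(Q-\lambda)$ for polynomials $Q$ and $|\lambda|>\max_M|Q|$. By compactness there is $\delta>0$ such that the maps $Z\mapsto(1-t)Z+tb$, with $|b|<\delta$ and $0\le t\le\delta$, send $M$ into $K$. Hence they send $K$ into $K$, and iterating them gives (ii).

The condition on the Levi cone is $C^2$-open. For (i), let $q$ be a point of the perturbed manifold near $p$. Add a small affine function to $P$ so that the sum vanishes at $q$ and its differential at $q$ is conormal. Its real part then has a nondegenerate strict global minimum at $q$. ∎

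The proposition applies to products of strictly convex hypersurfaces of positive CR dimension surrounding the origin. It also applies to the manifolds $\{ZZ^*=I\}$ of $a\times b$ matrices, $a<b$.

From now on $D$ is admissible, and $d(Z)=\operatorname{dist}(Z,\partial D)$. We write $\lesssim$ for inequalities with constants independent of the points and scales involved. By (ii), for $0<t\le1$ and a suitable $C$,
$$d(e^{-t}Z)\gtrsim t\quad(Z\in K),\qquad\{Z\in D: d(Z)\ge Ct\}\subset e^{-t}K. \tag{1.1}$$
By the Oka–Weil theorem, a function holomorphic near $K$ is a uniform limit of polynomials on $K$. In particular, it attains its maximum modulus on $M$.

Let $P$ be a polynomial as in (i) for the point $p_0$. Its differential at $p_0$ is conormal. After a real linear change of $z$, all rows $\Theta_j(p_0)$ are as close to $dP(p_0)$ as we wish. For $p\in M$ near $p_0$ put
$$P_{p,j}(Z)=P(Z)-P(p)+\ell_j(p)(Z-p),\qquad \ell_j=\Theta_j-dP .$$
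Then $dP_{p,j}(p)=\Theta_j(p)$, and the argument of Proposition 1.1 gives
$$\operatorname{Re}P_{p,j}(Z)\gtrsim|Z-p|^2\qquad(Z\in K). \tag{1.2}$$
The inequality passes from $M$ to $K$ because $|Z-p|^2$ is plurisubharmonic. It implies that the Levi form of each $\Theta_j$ is positive definite, so $M$ is strictly pseudoconvex. We cover $M$ by finitely many such charts and write $P_p$ for $P_{p,1}$ in any one of them.

For $p\in M$ consider the open convex cone
$$V_p=\{\lambda(b-p)+\xi:\ \lambda>0,\ |b|<\delta,\ \xi\in T_pM\}.$$
The set of pairs $(p,a)$ with $a\in V_p$ is open. We call a vector field $A$, holomorphic near $K$, *inward* if $A(p)\in V_p$ for all $p\in M$. For example, the radial field $-Z$ is inward.

**Lemma 1.2.** *If $A$ is inward, then $Z+tA(Z)\in D$ for all $Z\in K$ and all small $t>0$. This holds uniformly for compact families of inward fields.*

*Proof.* Let $a=\lambda(b-p)+\xi\in V_p$. Choose $q\in M$ with $q=p+t\xi+O(t^2)$. Then
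$$p+ta=(1-\lambda t)q+\lambda t\,(b+O(t))\in K$$
for small $t$, locally uniformly in $(p,a)$. So for small $t$ and small $b'\in\mathbb C^N$, the map $Z+t(A(Z)+b')$ sends $M$ into $K$. By the maximum principle it sends $K$ into $K$. ∎

**Lemma 1.3.** *Let $p\in M$ and $\kappa>0$, and let $E$ be a compact subset of $\overline{V_p}$. There is a function $\chi$, holomorphic near $K$, with $\chi(p)=1$ and $|\chi|\le1$ on $K$, such that the fields $\chi(Z)a-\kappa Z$, $a\in E$, are inward.*

*Proof.* Take $\chi=(1+\lambda P_p)^{-\theta}$, so that $|\arg\chi|\le\pi\theta/2$ on $K$. The vectors $ta-\kappa p$, with $0\le t\le1$ and $a\in E$, form a compact subset of $V_p$. Hence for small $\theta$ the condition holds on a neighborhood of $p$ independent of $\lambda$. For large $\lambda$, the function $\chi$ is as small as we wish outside that neighborhood, so the condition holds there too. ∎

**Lemma 1.4.** *Let $p\in M$ and $\epsilon>0$, and let $E\subset V_p$ be compact. There is $\eta>0$ such that, for $Z\in K\cap B(p,\eta)$, $a,b\in E$ and $0<r\le t\le\eta$, we have $Z+ta\in D$, $d(Z+ta)\gtrsim t$, and*
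$$u(Z+ta)\lesssim(t/r)^{1+\epsilon}\,u(Z+rb)$$
*for every positive pluriharmonic function $u$ on $D$.*

*Proof.* Since $M$ is generic, there is $v\in V_p$ with $iv\in T_pM$. Put $\vartheta=\pi/(2+2\epsilon)$. The arc $\{e^{i\theta}v:|\theta|\le\vartheta\}$ lies in $V_p$. Choose a compact convex set $E_1\subset V_p$ whose interior contains this arc and $E$.

Apply Lemma 1.3 to a compact neighborhood $E_2\subset V_p$ of $E_1$, with $\kappa$ small. For $Z$ near $p$ and $a\in E_1$, the vector $a_1=(a+\kappa Z)/\chi(Z)$ lies in $E_2$. The corresponding inward field takes the value $a$ at $Z$. So Lemma 1.2 gives $Z+tE_1\subset D$ for small $t$.

Harnack's inequality on this set shows that $u(Z+ta)\approx u(Z+tv)$ for $a\in E$. Harnack's inequality for $\zeta\mapsto u(Z+\zeta v)$ on the truncated sector $|\arg\zeta|<\vartheta$ has exponent $\pi/(2\vartheta)=1+\epsilon$. ∎

By compactness of $M$, we obtain in particular
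$$u(e^{-t}Z)\lesssim(t/r)^{1+\epsilon}u(e^{-r}Z) \tag{1.3}$$
for all $Z\in K$ sufficiently close to $M$ and all small $r\le t$.

## 2. A Hopf lemma for the hull

Let $F:D\to D'$ be a biholomorphic map of admissible domains in $\mathbb C^N$. Primes denote the objects attached to $D'$. Put
$$G=F^{-1},\qquad X(Z)=dF(Z)^{-1}=dG(F(Z)).$$
Constants may now depend on $F$.

We begin with a crude estimate. By Harrington [Ha], a bounded pseudoconvex Lipschitz domain carries a negative plurisubharmonic function comparable to $-d^{\,\theta}$ for some $\theta>0$. Take such a function on $D'$, compose it with $F$, and change the sign. We get a positive superharmonic function on $D$. By the Hopf lemma for the cones over $B(0,\delta/2)$, it is bounded below by a power of $d$. Hence there is an integer $m$ such that
$$d'(F(Z))\gtrsim d(Z)^m,\qquad |X(Z)|\lesssim d(Z)^{-m}. \tag{2.1}$$
The second bound is Cauchy's estimate for $G$.

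We also need a fact in one variable. Let $R=\{\zeta=s+it:|s|<r_0,\ 0<t<r_0\}$ and $R_1=\frac12R$. If $H\in C^1(R)$ and $|\bar\partial H|\le L$, let $\hat H$ be $H$ minus the Cauchy transform of $\bar\partial H$. Then $\hat H$ is holomorphic, depends linearly on $H$, and satisfies $|\hat H-H|\le C_0L$.

**Lemma 2.1.** *Suppose $|H|\le Lt^{-m}$ and $|\bar\partial H|\le L$ on $R$, and $\liminf\operatorname{Re}H\ge0$ at every point of the side $t=0$. Then $\operatorname{Re}H\ge-CL$ on $R_1$, where $C$ depends only on $m$ and $r_0$.*

*Proof.* Let $v=\max(-\operatorname{Re}\hat H-C_0L,\,0)$, extended by zero for $t\le0$. It is subharmonic on the square $|s|,|t|<r_0$, and $v\lesssim L|t|^{-m}$.

On the square $|s|,|t|\le\frac34r_0$, let $\varrho$ be the distance to the boundary. Let $\varrho^mv$ attain its maximum $S>0$ at $\zeta_0$, and put $\varrho_0=\varrho(\zeta_0)$. On the circle $|\zeta-\zeta_0|=\varrho_0/2$ we have $v\le2^mS\varrho_0^{-m}$. Outside a part of this circle of relative length $2^{-m-1}$ we have $|t|\ge c_m\varrho_0$, hence $v\lesssim L\varrho_0^{-m}$. The mean value inequality gives $S\le S/2+CL$. ∎

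The main estimate is the following.

**Proposition 2.2.** *There is $\nu\in(0,1)$, depending only on $D'$, with the following property. For every $\epsilon>0$ there are $c,C>0$ such that the following holds for all $p\in M$, $p'\in M'$ and $0<\sigma<c$. Put*
$$\omega=\operatorname{Re}P'_{p'}\big(F(e^{-\sigma}p)\big).$$
*Then every point $Z'$ with*
$$|Z'-F(e^{-\sigma}p)|<c\,\sigma^{1+\epsilon}\Big(\frac{\sigma}{\sigma+\omega}\Big)^{\nu}$$
*lies in $D'$ and satisfies $\operatorname{Re}P_p(G(Z'))\le C\sigma$.*

*Proof.* By compactness we may restrict $p$ to a small neighborhood of a point $p_0$. We use the coordinates of Section 1.

*Step 1. Curves and boxes.* By (1.2), the nonzero forms $\operatorname{Re}\Theta_j(p_0)$ are nonnegative on the open cone $V_{p_0}$, hence positive there. So $e_0=d\rho(p_0)(-p_0)$ is nonzero. Fix an open cone $\Gamma\subset\mathbb R^k$ around $e_0$, so narrow that the unit vectors $(e,0)$, $e\in\Gamma$, lie in a compact subset of $V_{p_0}$. Put
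$$\Psi(y,w,\xi)=\sum_{l=0}^{m+1}\frac{(-i\xi\cdot\partial_y)^l}{l!}\big(h(y,w)+iy,\ w\big),\qquad\xi\in\mathbb R^k .$$
This is a local diffeomorphism at $0$, and $\rho\circ\Psi=\xi+o(|\xi|)$ as $(y,w,\xi)\to0$.

For small $(y,w)$, a unit vector $e\in\Gamma$, and small $r_0$, consider
$$\gamma(s+it)=\Psi(y-se,w,te),\qquad s+it\in R.$$
It is the Taylor extension of order $m+1$ of a curve $\gamma(s)$ in $M$, so $\bar\partial\gamma=O(t^{m+1})$. Also $\gamma(s+it)=\gamma(s)+ta$, with $a$ in a compact subset of $V_{p_0}$. By Lemma 1.4, $\gamma(R)\subset D$ and $d(\gamma(s+it))\approx t$. Consequently, if $Y$ is holomorphic on $D$ and $|Y|\lesssim d^{-m}$, then
$$|Y\circ\gamma|\lesssim t^{-m},\qquad|\bar\partial(Y\circ\gamma)|\lesssim1. \tag{2.2}$$
All estimates below are uniform in $\gamma$.

Define a norm and the corresponding boxes by
$$\|a\|=\sigma^{-1/2}|a|+\sigma^{-1}|\Theta(p)a|,\qquad Q_\lambda=\{e^{-\sigma}p+a:\|a\|<\lambda\}.$$
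On $Q_\lambda$ we have $\rho=\sigma(e_0+O(\lambda)+o(1))$ as $p\to p_0$ and $\sigma\to0$. Fix $\lambda$ so small that every point of $Q_{3\lambda}$ has the form $\gamma(it)$, with $t\approx\sigma$, for one of our curves.

*Step 2. Positivity.* Fix $\gamma$ and $j$. Let $\ell(\zeta)$ be the Taylor extension of order $m+1$ of $\ell_j(\gamma(s))$. Define the row vector
$$\phi=(dP(\gamma)+\ell)\,X(\gamma)=(\Theta_jX)(\gamma)+O(t|X(\gamma)|). \tag{2.3}$$
For a field $A$ holomorphic near $K'$, put $H_A=\phi\cdot A(F\circ\gamma)$. By (2.1) and (2.2), $\bar\partial H_A$ is bounded. We claim that
$$\operatorname{Re}\hat H_A\ge-C\ \text{ on }R_1\quad\text{if $A$ is inward on }K', \tag{2.4}$$
uniformly for compact families of fields.

By Lemma 1.2, for small $\tau>0$ the map
$$\Phi_\tau=G\circ(\mathrm{id}+\tau A)\circ F$$
sends $D$ into $D$. It satisfies $|\Phi_\tau-\mathrm{id}|\lesssim\tau d^{-m}$. Indeed, if $\tau\max|A|\le d'(F(Z))/2$, this follows from Cauchy's estimate and (2.1). Otherwise it follows from (2.1) and the boundedness of $D$. Consider
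$$H_\tau=\tau^{-1}\big[P(\Phi_\tau\circ\gamma)-P(\gamma)+\ell\cdot(\Phi_\tau\circ\gamma-\gamma)\big].$$
By (2.2), it obeys the two bounds of Lemma 2.1 with $L$ independent of $\tau$. The bracket equals $P_{\gamma(s),j}(\Phi_\tau(\gamma(\zeta)))+O(t)$. So by (1.2), the boundary condition of that lemma also holds. Thus $\operatorname{Re}H_\tau\ge-C$ on $R_1$. Since $H_\tau\to H_A$ pointwise as $\tau\to0$, the claim follows.

*Step 3. Growth of $\phi$.* The fields $-e^{\pm i\vartheta}Z$ are inward on $K'$ for some $\vartheta\in(0,\pi/2)$ depending only on $D'$. Put $\nu=1-2\vartheta/\pi$. By (2.4), for a large constant $C$, the function $H_0=\hat H_{-Z}+C$ takes values in the sector $|\arg|<\nu\pi/2$. Then $H_0^{1/\nu}$ has positive real part, and the Schwarz lemma gives $|H_0(it)|\lesssim t^{-\nu}$ for $t\le r_0/4$.

The fields $b-Z$ with $|b|\le\delta'/2$ are inward as well. So (2.4) yields $|\phi|\lesssim\operatorname{Re}H_0+1$, and therefore
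$$|\phi(it)|\lesssim t^{-\nu}. \tag{2.5}$$

We next show that $\phi$ hardly grows while $F\circ\gamma$ stays near $p'$. Let $\kappa>0$. Apply Lemma 1.3 at each point $q'\in M'$, with $E$ the unit ball of $T_{q'}M'$. By compactness, we can select finitely many pairs $(q',\chi)$ and a number $\eta>0$ so that, whatever $p'$ is, one of the pairs has $|\chi|\ge1/2$ on $K'\cap B(p',\eta)$. We use that pair.

For unit $\xi\in T_{q'}M'$, both fields $\pm\chi\xi-\kappa Z$ are inward. Hence
$$|\operatorname{Re}\hat H_{\chi\xi}|\le\kappa\operatorname{Re}H_0+C_\kappa\quad\text{on }R_1 .$$
The right side is a positive harmonic function. The Herglotz formula on the disc $|\zeta-it|<t$ then bounds $|\hat H_{\chi\xi}(it/2)-\hat H_{\chi\xi}(it)|$ by an absolute multiple of its value at $it$.

Put $\psi=\chi(F\circ\gamma)\,\phi$, so that $H_{\chi\xi}=\psi\xi$. Since $T_{q'}M'$ spans $\mathbb C^N$ over $\mathbb C$, we obtain
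$$|\psi(it/2)-\psi(it)|\le C_1\kappa|\phi(it)|+C_\kappa ,$$
with $C_1$ depending only on $D'$. Choose $\kappa$ so that $1+2C_1\kappa\le2^\epsilon$. Then
$$|\psi(it/2)|\le2^\epsilon|\psi(it)|+C\quad\text{whenever }F(\gamma(it))\in B(p',\eta). \tag{2.6}$$

Now let $\gamma(it_0)\in Q_{2\lambda}$, so that $t_0\approx\sigma$. The function $u=\operatorname{Re}P'_{p'}\circ F$ is positive and pluriharmonic on $D$. Harnack's inequality in $Q_{3\lambda}$ and Lemma 1.4 give
$$u(\gamma(it))\lesssim(t/\sigma)^{1+\epsilon}\omega$$
for all small $t\ge t_0$. Put $t_1=c\,\sigma^{1+\epsilon}/(\sigma+\omega)$ with $c$ small. By (1.2), $F(\gamma(it))\in B(p',\eta)$ for $t_0\le t\le t_1$.

If $t_1\le t_0$, we use (2.5) directly. Otherwise we use (2.5) at the largest $t=2^Jt_0\le t_1$ and descend to $t_0$ by (2.6). In both cases
$$|\phi(it_0)|\lesssim\sigma^{-\epsilon}t_1^{-\nu}\lesssim\Lambda,\qquad\text{where }\Lambda:=\sigma^{-2\epsilon}(1+\omega/\sigma)^\nu .$$
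As $\gamma$ and $j$ were arbitrary, (2.3) gives
$$|\Theta X|\lesssim\Lambda+\sigma|X|\quad\text{on }Q_{2\lambda}. \tag{2.7}$$

*Step 4. The remaining rows of $X$.* Let $\lambda\le\lambda_1<\lambda_2\le2\lambda$. Take $Z\in Q_{\lambda_1}$, a unit vector $\xi\in T^c_pM$, and $r=(\lambda_2-\lambda_1)\sqrt\sigma$. The disc $Z+\tau\xi$, $|\tau|\le r$, lies in $Q_{\lambda_2}$. Expand $\Theta_1$ to first order and use $\bar\tau=r^2/\tau$ on the circle. This gives
$$\frac1{2\pi i}\oint_{|\tau|=r}(\Theta_1X)(Z+\tau\xi)\,d\tau=r^2(\bar\partial_\xi\Theta_1)(Z)X(Z)+O\big(r^3\sup_{Q_{\lambda_2}}|X|\big).$$
Let $\xi$ run over an orthonormal basis of $T^c_pM$. Since the Levi form of $\Theta_1$ is nondegenerate, the rows $\bar\partial_\xi\Theta_1(Z)$ and $\Theta_j(Z)$ form a uniformly invertible matrix. Together with (2.7), this yields
$$\sup_{Q_{\lambda_1}}|X|\lesssim\sigma^{-1/2}\Lambda+\sigma^{1/2}\sup_{Q_{\lambda_2}}|X| .$$
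We start from (2.1) and apply this inequality to $2m$ nested boxes. We get $|X|\lesssim\sigma^{-1/2}\Lambda$ on $Q_\lambda$, and then $|\Theta X|\lesssim\Lambda$ by (2.7). Since $\Theta-\Theta(p)=O(\sqrt\sigma)$ on $Q_\lambda$, it follows that
$$\|X(Z)a\|\lesssim|a|\,\Lambda/\sigma\qquad(Z\in Q_\lambda,\ a\in\mathbb C^N).$$

Let $|a|<c\sigma/\Lambda$ with $c$ small. The solution of $\dot Z=X(Z)a$, $Z(0)=e^{-\sigma}p$, stays in $Q_\lambda$ up to time $1$. It satisfies $F(Z(1))=F(e^{-\sigma}p)+a$. Finally, $|P_p|\lesssim\sigma$ on $Q_\lambda$, because $dP_p(p)$ vanishes on $T^c_pM$. This proves the proposition with $2\epsilon$ in place of $\epsilon$. ∎

## 3. The extension theorem

**Theorem 3.1.** *Let $D,D'\subset\mathbb C^N$ be admissible domains with Shilov boundaries $M,M'$, and let $F:D\to D'$ be biholomorphic.*

*(a) $F$ extends to a homeomorphism $\overline D\to\overline{D'}$ taking $M$ onto $M'$. The extension and its inverse are Hölder continuous, with an exponent depending only on $D$ and $D'$.*

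*(b) If $M$ and $M'$ have generating Levi forms, then all derivatives of $F$ and $F^{-1}$ extend continuously to the closures. In particular, $F:M\to M'$ is a $C^\infty$ CR diffeomorphism.*

*(c) If, in addition, $M$ and $M'$ are real analytic, then $F$ extends to a biholomorphic map between neighborhoods of $\overline D$ and $\overline{D'}$.*

*Remark.* Star-shapedness supplies the inward fields and the strict inequality $\nu<1$, on which the proof depends. We do not know whether it can be dropped. For hypersurfaces, the theorem gives only the star-shaped case of [F].

*Proof.* The idea is to write a value of $F$ near $p\in M$ as an average over a slightly shrunken copy of $M'$. The map $G$ sends most points of this average close to $p$, and at such points Proposition 2.2 for $G$ loses little.

Choose $\nu<1$ so that Proposition 2.2 holds for both $F$ and $G$. Put $\beta=(1-\nu^2)/4$, and let $\epsilon>0$ be small depending on $\nu$. We first show that
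$$|F(e^{-2\sigma}p)-F(e^{-\sigma}p)|\lesssim\sigma^\beta \tag{3.1}$$
for $p\in M$ and small $\sigma$.

Put $s=\sigma^{1+\nu+2\epsilon}$. The quantity $\omega$ in Proposition 2.2 is bounded, so $d'(F(e^{-\sigma}p))\gtrsim\sigma^{1+\nu+\epsilon}$. By (1.1), the point $e^sF(e^{-\sigma}p)$ lies in $K'$. Let $\mu$ be a probability measure on $M'$ representing this point for polynomials. By the Oka–Weil theorem,
$$f(F(e^{-\sigma}p))=\int_{M'}f(e^{-s}q')\,d\mu(q')\qquad\text{for all }f\in\mathcal O(D'). \tag{3.2}$$

Write $Z(q')=G(e^{-s}q')$. Taking $f=P_p\circ G$ in (3.2) gives
$$\int\operatorname{Re}P_p(Z(q'))\,d\mu(q')=\operatorname{Re}P_p(e^{-\sigma}p)\lesssim\sigma .$$
The integrand is nonnegative. So, outside a set of $\mu$-measure $O(\sigma^\beta)$,
$$\operatorname{Re}P_p(Z(q'))\le\sigma^{1-\beta}. \tag{3.3}$$

Fix $q'$ satisfying (3.3), and put $Z=Z(q')$ and $u=\operatorname{Re}P'_{q'}\circ F$. Apply Proposition 2.2 to $G$ at the point $q'$ and depth $s$, with $p$ in the role of $p'$. By (3.3), we have $s/(s+\omega)\gtrsim\sigma^{\nu+2\epsilon+\beta}$. Hence
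$$u(e^{-r}Z)\lesssim s,\qquad r=c\,s^{1+\epsilon}\sigma^{\nu(\nu+2\epsilon+\beta)} .$$
By (1.2) and (3.3), the point $Z$ is close to $p$. So (1.3) applies and gives
$$u(e^{-\sigma}Z)\lesssim(\sigma/r)^{1+\epsilon}s .$$
The right side is a constant times a power of $\sigma$. As $\epsilon\to0$, the exponent tends to $1-\nu(\nu+\beta)>3\beta$. Thus $u(e^{-\sigma}Z)\lesssim\sigma^{2\beta}$ for small $\epsilon$, and (1.2) yields
$$|F(e^{-\sigma}Z(q'))-q'|\lesssim\sigma^\beta .$$

Now apply (3.2) to the components of $f(Z')=F(e^{-\sigma}G(Z'))-Z'$. We get
$$F(e^{-2\sigma}p)-F(e^{-\sigma}p)=\int_{M'}\big[F(e^{-\sigma}Z(q'))-e^{-s}q'\big]\,d\mu(q').$$
The integrand is bounded, and it is $O(\sigma^\beta)$ outside a set of measure $O(\sigma^\beta)$. This proves (3.1).

By the maximum principle, (3.1) holds with $p$ replaced by any $Z\in K$. Summing over dyadic scales, we see that $F$ extends continuously to $K$ and that $|F(e^{-\sigma}Z)-F(Z)|\lesssim\sigma^\beta$. Cauchy's estimate gives $|dF|\lesssim1/\sigma$ within distance $c\sigma$ of $e^{-\sigma}K$. Taking $\sigma=|Z_1-Z_2|^{1/2}$ for two points of $K$ shows that $F$ is Hölder with exponent $\beta/2$. The same applies to $G$, and the two extensions are inverse to each other.

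Both extensions are uniform limits of polynomial maps. For $p'\in M'$, the function $\exp(-P'_{p'}\circ F)$ attains its maximum modulus on $K$ only at $G(p')$. Hence $G(p')\in M$. By symmetry $F(M)=M'$, and (a) follows.

To prove (b), note that $F|_M$ and $G|_{M'}$ are CR, being uniform limits of polynomial maps. Tumanov's theorem [T2, Theorem 1.2] states that a homeomorphism between $C^\infty$ generic strictly pseudoconvex manifolds in $\mathbb C^N$ with generating Levi forms is $C^\infty$, provided it and its inverse are CR and Hölder. So $F|_M$ is smooth.

A function holomorphic in a wedge and continuous up to the edge, with smooth boundary values, is smooth up to the edge in smaller wedges [BER, Chapter VII]. Hence each derivative of $F$ is bounded on $e^{-t}M$, uniformly for small $t$. By the maximum principle it is bounded on $e^{-t}K$, and so on $D$. The same holds for $G$. This proves (b).

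For (c) we use [BJT]: a smooth CR diffeomorphism between real analytic generic manifolds is real analytic if it extends to a wedge and the target is essentially finite. Strictly pseudoconvex manifolds are essentially finite, so $F$ extends holomorphically to a neighborhood of $M$. Therefore $|\partial^\alpha F|\le C\alpha!\,r^{-|\alpha|}$ on $e^{-t}M$, with $C$ and $r$ independent of small $t$. By the maximum principle these bounds hold on all of $D$. For small $t>0$, the Taylor series at $Z\in D$ then defines $F(e^tZ)$, and continues $F$ to $e^tD\supset K$. The map $G$ continues in the same way, and the continuations are inverse to each other near $K$ and $K'$. ∎

For the manifolds of Proposition 1.1, the hull and the CR structure determine each other.

**Corollary 3.2.** *Let $M$ and $M'$ be connected manifolds in $\mathbb C^N$ satisfying the hypotheses of Proposition 1.1. Then restriction to $M$ is a bijection between biholomorphic maps $D\to D'$ and smooth CR diffeomorphisms $M\to M'$.*

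*Proof.* The restriction is defined by Theorem 3.1, and it is injective by the maximum principle. For surjectivity, it suffices to show that every continuous CR function on $M$ lies in the uniform closure $\mathcal P$ of the polynomials, and likewise on $M'$. Indeed, a CR diffeomorphism and its inverse then extend to mutually inverse maps between $K$ and $K'$, holomorphic in the interiors. An injective holomorphic map is open, so these maps preserve the interiors.

By [BP], compactness, and the uniqueness of wedge extensions, there is $t_0>0$ such that every continuous CR function $f$ extends holomorphically to
$$\{e^{-t}p+a:\ p\in M,\ 0<t<t_0,\ |a|<t_0t\}.$$
The extension is continuous up to $M$ and has the same sup norm as $f$. Fix $t\in(0,t_0)$ and put $Tf(Z)=f(e^{-t}Z)$. Then $T$ does not increase the sup norm on $M$, and $Tf$ is holomorphic in a fixed neighborhood of $M$. Also $\partial^\alpha Tg=e^{-t|\alpha|}T\partial^\alpha g$ for $g$ holomorphic near $M$. Hence
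$$|\partial^\alpha T^lf|\le C\alpha!\,r^{-|\alpha|}e^{-(l-1)t|\alpha|}\quad\text{on }M .$$
For large $l$, the Taylor series of $T^lf$ at the points of $M$ all converge on a ball containing $K$. Since $M$ is connected, they define a single function. So $T^lf\in\mathcal P$.

It remains to check that $Tg\in\mathcal P$ implies $g\in\mathcal P$. If $Tg\in\mathcal P$, then $Tg$ extends holomorphically to $D$. By uniqueness, $g(e^{-s}\,\cdot)\in\mathcal P$ for $s$ slightly larger than $t$. Let $\mu$ be a measure on $M$ annihilating $\mathcal P$. The function $s\mapsto\int g(e^{-s}p)\,d\mu(p)$ is real analytic on $(0,t_0)$ and vanishes on an interval, so it vanishes identically. Letting $s\to0$ gives $\int g\,d\mu=0$. By the Hahn–Banach theorem, $g\in\mathcal P$. ∎

In particular, the interior of the hull of a small perturbation $M$ of a product of spheres $S^{2n_j-1}$, $n_j\ge2$, is biholomorphic to the product of the corresponding balls exactly when $M$ is CR diffeomorphic to the product of spheres.
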